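\documentclass[12pt]{article}
\usepackage{amsmath}\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\rf}[1]{(\ref{#1})}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\HH{\mathcal{H}}
\def\II{\mathcal{I}}
\def\VV{\mathcal{V}}
\def\Dis{\operatorname{Dis}}
\def\Res{\operatorname{Res}}
\def\Sym{\operatorname{Sym}}
\def\const{\mathrm{const}}
\def\ve{\varepsilon}
\def\om{\omega}
\def\la{\lambda}
\def\St{\tilde{\Sigma}}

\begin{document}
\begin{center}
{\Large\bf Hyperbolic plane curves and product formulas\\[.2cm]
for Bessel functions at $\beta=8/3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compute an integral of a power of the discriminant over the cone of positive
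differentials on a real algebraic curve. From it we derive positive product formulas for
the multivariate Bessel functions and for the Jack polynomials with parameter $\beta=8/3$,
in any number of variables. Thus the $\beta$-sum and the $\beta$-product of two arbitrary
spectra are probability measures at this value of $\beta$.
\end{abstract}

\section{Introduction}
The multivariate Bessel function $J_N(\la;\xi)$, $\la\in\R^N$, $\xi\in\C^N$, depends on a
parameter $\beta=2\theta>0$. For $\beta=1,2,4$ it is the Laplace transform of a uniformly
distributed real, complex or quaternionic Hermitian matrix with spectrum $\la$. Adding two
independent matrices, one finds
\be\label{prod}
J_N(\la;\xi)\,J_N(\mu;\xi)=\int J_N(\nu;\xi)\,d\pi_{\la,\mu}(\nu)
\ee
with a probability measure $\pi_{\la,\mu}$. A long-standing conjecture says that \rf{prod}
holds with a probability measure for every $\beta$. In Dunkl theory it is the type $A$ case
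of the conjecture of R\"osler \cite{R}; its multiplicative counterpart is stated in
\cite{RV1}. In random matrix theory both were posed by Gorin and Marcus
\cite[Conjecture 2.1]{GM}, who use them to define sums and products of matrices at general
$\beta$. Both would follow from Stanley's positivity conjecture for Jack polynomials
\cite[Conjecture 8.3]{St}.

\vskip .1cm
Positivity is classical for $N=2$ and for a summand of rank one, see \cite{FR}. It was
established for radial test functions in \cite{R}, and in the limit $N\to\infty$ with
$N\beta$ fixed in \cite{M}; see \cite{RV2} for a survey. For arbitrary $N$ and arbitrary
spectra, the published cases known to us are $\beta=1,2,4$ and the limits $\beta=0,\infty$.
In this paper we prove the additive and the multiplicative conjectures for all $N$ and all
spectra at $\beta=8/3$. We obtain nothing for other values of $\beta$.

\vskip .1cm
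In place of a pair of matrices $A,B$ we use a hyperbolic ternary form $f$, which plays the
role of $\det(t-xA-yB)$. Such forms were applied to Horn's problem by Speyer \cite{Sp}, on
the basis of the theorem of Helton and Vinnikov \cite{HV}. In place of a corner of the pair
we use a form $g$ which interlaces $f$. We give the pair $(f,g)$ the weight
$|T(f,g)|^{-1/6}$, where $T$ is the tact invariant, and integrate in two orders, as
Anderson \cite{A} did with interlacing polynomials in one variable in his evaluation of the
Selberg integral.

\vskip .1cm
Both integrations are instances of one statement about differentials on a real curve of
any genus. We prove it with a second order operator acting on the zeros of a differential.
Operators of this shape are familiar from separation of variables in conformal field theory
\cite{RT,HS}. The cancellation which singles out $\beta=8/3$ is the one responsible for the
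locality of $\mathrm{SLE}_6$ \cite{LSW}. No results of these papers are used below.

\vskip .1cm
Section 2 collects the necessary facts on Bessel functions and on hyperbolic forms. In
Section 3.1 we define the measure on positive differentials and state its main property.
Section 3.2 describes what happens to this measure when a pole is removed. The second order
operator is constructed in Sections 3.3--3.4 and applied in Section 3.5. In Sections
4.1--4.2 we return to plane curves and perform the two integrations. The product formulas
are derived in Section 4.3. The Appendix contains a uniform bound for integrals of negative
powers of polynomials.

\section{Bessel functions and hyperbolic forms}
Throughout the paper $\theta=4/3$.

\subsection{Dixon--Anderson kernel}
A spectrum of size $n$ is a real vector $\la=(\la_1\geq\dots\geq\la_n)$. We write
$|\la|=\sum\la_i$ and $\Delta(\la)=\prod_{i<j}(\la_i-\la_j)$. Let $(w_1,\dots,w_n)$ be a
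random point of the simplex $\sum w_i=1$ with density $\const\prod w_i^{\theta-1}$. Denote
by $\Lambda(\la,d\la')$ the law of the $n-1$ roots of $\sum_iw_i\prod_{j\neq i}(t-\la_j)$.
If $\Delta(\la)\neq0$ then, by \cite{A},
\be\label{DA}
\Lambda(\la,d\la')=\const\cdot\Delta(\la)^{1-2\theta}\Delta(\la')
\prod_{i,j}|\la_i-\la'_j|^{\theta-1}\,d\la'
\ee
on the set of $\la'$ interlacing $\la$. The Bessel functions are continuous in $\la$ and are
determined by $J_1(\la;\xi)=e^{\la\xi}$ and
\be\label{recJ}
J_n(\la;\xi_1,\dots,\xi_n)=\int e^{\xi_n(|\la|-|\la'|)}
J_{n-1}(\la';\xi_1,\dots,\xi_{n-1})\,\Lambda(\la,d\la')\ ,
\ee
see \cite{GK} and \cite[Section 2]{GM}. For a partition $\kappa$ with at most $n$ parts, let
$P_\kappa$ be the Jack polynomial in $n$ variables with parameter $\alpha=1/\theta$,
normalized by $P_\kappa(1,\dots,1)=1$. Then
\be\label{recP}
P_{\kappa+(1^n)}(\la)=\la_1\cdots\la_n\,P_\kappa(\la)\ ,\qquad
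P_\kappa(\la)=\int P_\kappa(\la')\,\Lambda(\la,d\la')\ \text{ if }\kappa_n=0\ ,
\ee
see \cite{OO} for the second formula.

\subsection{Interlacing forms}\label{secforms}
Put $e=(1,0,0)$. Let $\HH_n$ be the set of real forms $f(t,x,y)$ of degree $n$ such that
$f(e)=1$ and $f(\cdot,x,y)$ has $n$ distinct real roots for every real $(x,y)\neq0$. It is an
open subset of an affine space; $df$ is the Lebesgue measure in the coefficients. Denote by
$\la(f)$, $\mu(f)$, $\nu(f)$ the roots at $(x,y)=(1,0)$, $(0,1)$, $(1,1)$. The sum of the
roots is linear in $(x,y)$, and the sum of their squares is a nonnegative quadratic form.
Hence
\be\label{trace}
|\nu(f)|=|\la(f)|+|\mu(f)|\ ,\qquad \|\nu(f)\|\leq\|\la(f)\|+\|\mu(f)\|
\ee
for the Euclidean norm. The component of $e$ in $\{f\neq0\}\subset\R^3$ is the
hyperbolicity cone of $f$. By \cite{G} it is convex, and every real projective line through
a point of this cone meets the curve $f=0$ in real points only.

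\vskip .1cm
Let $\II_n\subset\HH_n\times\HH_{n-1}$ consist of the pairs $(f,g)$ whose roots strictly
interlace for every real $(x,y)\neq0$.

\vskip .1cm
The pairs of complex ternary forms $f,g$ of degrees $n\geq2$ and $n'=n-1$ which do not meet
in exactly $nn'$ distinct points form an irreducible hypersurface. Its equation $T(f,g)$ is
the tact invariant. It has degree $n'(2n+n'-3)$ in $f$ and degree $n(n+2n'-3)$ in $g$, see
\cite{Sa,B}. By irreducibility, $|T|$ does not change when a multiple of $g$ is added to
$f$, or when $x$ and $y$ are exchanged. We equip $\II_n$ with the measure
$$d\sigma_n=|T(f,g)|^{-1/6}\,df\,dg$$
and write its projection to $\HH_n$ as $M(f)\,df$. For $f\in\HH_1$ we set $M(f)=1$.

\vskip .2cm
{\it Example.} Let $n=2$. Then $g=t-\ell'$ and $f=(t-\ell)g-h$, where $\ell,\ell'$ are linear
forms in $x,y$ and $h$ is a positive definite quadratic form in $x,y$. The weight is
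$(\det h)^{-1/6}$ up to a constant. This is the Wishart weight $(\det h)^{(\beta-3)/2}$ of the
Gram matrix of two vectors in dimension $\beta=8/3$.

\section{Positive differentials}
\subsection{Discriminant measure}
Let $C$ be a smooth connected projective curve of genus $\gamma$, defined over $\R$. We
assume that $C(\R)$ is the boundary of a compact subsurface of $C$, and orient it
accordingly. Local coordinates at real points are chosen real and increasing. By the Stokes
formula,
\be\label{stokes}
\text{a holomorphic differential which is $\geq0$ on $C(\R)$ is zero.}
\ee

Let $\Sigma\subset C(\R)$ consist of $k\geq2$ points. The space $V_\Sigma=H^0(C,K_C(2\Sigma))$
of differentials with at most double poles at $\Sigma$ has dimension $\gamma-1+2k$. Let
$V^+_\Sigma$ be the cone of its real elements which are $\geq0$ on $C(\R)$. Fix a local
coordinate $z$ centered at each $p\in\Sigma$, and let $w_p(\om)$ be the coefficient of
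$dz/z^2$ in $\om$. An element of $V_\Sigma^+$ has no simple poles. So by \rf{stokes} the map
$w=(w_p):V^+_\Sigma\to\R_{\geq0}^\Sigma$ is proper.

\vskip .1cm
By the zeros of $\om\neq0$ we mean the points of the effective divisor
$\operatorname{div}\om+2\Sigma$, which has degree $d=2\gamma-2+2k$. The diagonal divisor of
$\Sym^dC$ cuts out on $V_\Sigma$ a real homogeneous polynomial $\Dis_\Sigma$, defined up to a
factor. Locally it is a unit times the product of the discriminants of the Weierstrass
polynomials at the zeros. Its zero set is the dual variety of the curve embedded by
$K_C(2\Sigma)$, and so is irreducible. By the Riemann--Hurwitz formula for a pencil, its
degree is $2d+2\gamma-2=6\gamma-6+4k$. Therefore the measure
$$dm_\Sigma=|\Dis_\Sigma(\om)|^{-1/6}\,d\om\qquad\text{on }V_\Sigma^+$$
is homogeneous of degree $k\theta$, whatever the genus. Here $d\om$ is a Lebesgue measure.

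\vskip .1cm
Call $\Sigma$ {\it separating} if it is the set of poles of a real rational function $a$ such
that $1/a$ is an increasing local coordinate at each point of $\Sigma$.

\begin{proposition}\label{main}{\slshape
If $\Sigma$ is separating, then the image of $m_\Sigma$ under $w$ is
$c\prod_{p\in\Sigma}w_p^{\theta-1}dw_p$ with a finite constant $c$.}
\end{proposition}
The proof is completed in Section \ref{secLaplace}. It goes through the Laplace transform
$$\Phi_\Sigma(u)=\int e^{-\sum u_pw_p}\,dm_\Sigma\ ,\qquad u_p>0\ .$$

\subsection{Removal of a pole}
In this section $\Sigma$ need not be separating.

\begin{lemma}\label{integr}{\slshape
(i) There is $c_1>1/4$ such that $|\Dis_\Sigma|^{-2c_1}$ is integrable in a complex
neighborhood of any nonzero $\om\in V^+_\Sigma$.

\vskip .1cm
(ii) The function $\Phi_\Sigma$ is finite.}
\end{lemma}
{\it Proof.} (i) The real zeros of $\om$ have even multiplicities, so its divisor of zeros
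has the form $D+\bar D$. Suppose that a holomorphic differential $\alpha\neq0$ vanishes on
$D$, and let $\alpha^*$ be the conjugate holomorphic differential. Then $\alpha\alpha^*/\om$
is holomorphic and $\geq0$ on $C(\R)$, contrary to \rf{stokes}. Hence the Abel map of
$\Sym^{d/2}C$ is a submersion at $D$ and at $\bar D$.

It follows that the variety $Y$ of pairs $(D_1,D_2)$ of divisors of degree $d/2$ with
$D_1+D_2\in|K_C+2\Sigma|$ is smooth near $(D,\bar D)$, and that both its projections to
$\Sym^{d/2}C$ are submersions there. The map $Y\to|K_C+2\Sigma|$ is finite and open. Up to
units, its Jacobian is the resultant $R$ of $D_1$ and $D_2$, and the discriminant pulls back
to $\delta_1\delta_2R^2$, where $\delta_i$ is the discriminant of $D_i$. So we have to
integrate $|\delta_1\delta_2|^{-2c_1}|R|^{2-4c_1}$ over $Y$. By the Cauchy--Schwarz
inequality it suffices that $|\delta_1|^{-4c_1}$ be locally integrable on $\Sym^{d/2}C$. In
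terms of the points $z_i$ of $D_1$ the integrand is $\prod_{i<j}|z_i-z_j|^{2-8c_1}$, which is
integrable when $c_1$ is close to $1/4$.

\vskip .1cm
(ii) By (i) and Lemma \ref{stab}, applied to a constant family, $m_\Sigma$ is locally finite
away from $0$. Now use homogeneity and the properness of $w$. \hfill$\square$

\vskip .2cm
Let $\Sigma=\Sigma'\sqcup\{p\}$ with $|\Sigma'|\geq2$. Choose real $\eta,\tau\in V_\Sigma$ with
polar parts $dz/z$ and $dz/z^2$ at $p$ and without double poles on $\Sigma'$. Write
$\om=\om_0+\rho\eta+w_p\tau$ with $\om_0\in V_{\Sigma'}$, and let $y=y(\om_0)$ be the value of
$\om_0/dz$ at $p$.

\begin{lemma}\label{remove}{\slshape
(i) The polynomial $\Dis_{\Sigma'}$ can be normalized so that
$$\Dis_\Sigma(\om_0+\ve\rho\eta+\ve^2w_p\tau)=
\ve^2\,\Dis_{\Sigma'}(\om_0)\,y^2(\rho^2-4w_py)+O(\ve^3)\ .$$

(ii) With this normalization and with $d\om=d\om_0\,d\rho\,dw_p$ we have
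$$\lim_{u_p\to\infty}u_p^\theta\,\Phi_\Sigma(u',u_p)=c_0\,\Phi_{\Sigma'}(u')\ ,$$
where $c_0>0$ is an absolute constant.}
\end{lemma}
{\it Proof.} (i) If $y\neq0$, exactly two zeros tend to $p$. Their discriminant is a unit
times $\ve^2(\rho^2-4w_py)+O(\ve^3)$. The other zeros tend to those of $\om_0\in V_{\Sigma'}$.
Thus the leading term is $\ve^2Q(\om_0)(\rho^2-4w_py)$, where $Q/\Dis_{\Sigma'}$ has no zeros
or poles outside $y=0$. This ratio has degree $2$, so it is a multiple of $y^2$.

\vskip .1cm
(ii) Put $u_p=\ve^{-2}$, and let $F_\ve(\om_0,\rho,w_p)$ be the left hand side in (i) divided
by $\ve^2$. Then
\be\label{resc}
u_p^\theta\,\Phi_\Sigma=\int e^{-u'\cdot w(\om_0)-w_p}\,|F_\ve|^{-1/6}\,d\om_0\,d\rho\,dw_p\ ,
\ee
over the set where $\om_0+\ve\rho\eta+\ve^2w_p\tau\in V^+_\Sigma$. The indicator of this set
converges almost everywhere to that of $\{\om_0\in V^+_{\Sigma'},\ \rho^2<4w_py\}$. The
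integral of $e^{-w_p}\bigl(y^2(4w_py-\rho^2)\bigr)^{-1/6}$ in $\rho$ and $w_p$ does not depend
on $y$; this is $c_0$. It remains to justify the passage to the limit.

Let $s=\sum_{q\in\Sigma'}w_q$, and consider first the part of \rf{resc} where
$1/2\leq s\leq1$ and $w_p$ is bounded. There $\om_0$ is bounded by the properness of $w$, and
$\rho$ is bounded by positivity near $p$. All limit points of $\om_0$ lie in
$V^+_{\Sigma'}\setminus0$. Choose a rational $c>1/6$ with $c\,(2+1/c_1)<1$. The function
$|F_0|^{-2c}$ is integrable in a complex neighborhood of every limit point. Indeed, the
integral of $|\rho^2-4w_py|^{-2c}$ in $\rho$ is locally bounded, and
$|y^2\Dis_{\Sigma'}|^{-2c}$ is integrable by Lemma \ref{integr} and the H\"older inequality. By
Lemma \ref{stab} the functions $|F_\ve|^{-1/6}$ are uniformly integrable on this part, so its
integral converges to the expected value.

Return to the original variables. We have shown in particular that
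$m_\Sigma\{1/2\leq s\leq1,\ w_p\leq\delta\}=O(\delta^\theta)$ for $\delta\leq1$. By homogeneity,
within the region $w_p\leq s$ the set $\{s\asymp2^i,\ u_pw_p\asymp2^j\}$ has
$u_p^\theta m_\Sigma$-mass $O(2^{i(k-1)\theta+j\theta})$. Multiplied by the exponential, these
bounds are summable over $i,j\in\mathbb Z$. The region $w_p\geq s$ contributes
$O(u_p^{\theta-k\theta})$, again by homogeneity. \hfill$\square$

\subsection{Zeros as coordinates}
Assume that $\Sigma$ is separating, and use the local coordinate $z=1/a$ at its points. This
only multiplies the $w_p$ by positive constants. The zeros of $\om\in V_\Sigma$ are
constrained by Abel's theorem. To make them independent we add movable poles.

\vskip .1cm
Choose distinct real points $q_0,q_1,\dots,q_\gamma$ outside $\Sigma$ such that no nonzero
holomorphic differential vanishes at $q_1,\dots,q_\gamma$. Keep $q_0$ fixed, let
$q=(q_1,\dots,q_\gamma)$ vary in a small polydisc, and put
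$\St=\Sigma\cup\{q_0,\dots,q_\gamma\}$. From now on $k$ and $d$ refer to $\St$. The spaces
$V_{\St}$ form a vector bundle $\VV$ over the polydisc. We choose $\Dis_{\St}$ and $d\om$ to
depend holomorphically on $q$, and write $w_l$ for $w_{q_l}$. By Abel's theorem, the divisor
of zeros together with $w_0$ identifies $\VV\cap\{w_0\neq0\}$ with an open subset of
$\Sym^dC\times\C^*$. So $w_0$ and the zeros $z_1,\dots,z_d$ are coordinates at a generic point.
Set $\partial_j=\partial/\partial z_j$ and define a multivalued function $\varrho$ by
$$\Dis_{\St}^{-1/6}\,dq\,d\om=\varrho\;dw_0\,dz_1\cdots dz_d\ .$$
In a local coordinate write $\om=\om(z)dz$ and put
$$\om_j'=\om'(z_j)\ ,\qquad h_j=\frac{\om''(z_j)}{2\om'(z_j)}\ .$$

Let $\alpha_1,\dots,\alpha_\gamma$ be the holomorphic differentials with
$\alpha_l(q_i)=\delta_{li}$. Let $S(z,\zeta)$ be the differential in $z$ which has simple poles
with residues $1$ and $-1$ at $\zeta$ and $q_0$ and vanishes at $q_1,\dots,q_\gamma$. As a
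function of both variables it has only simple poles, along $z=\zeta$, $z=q_0$ and
$\zeta=q_l$, $l\geq1$.

\begin{lemma}\label{var}{\slshape
(i) We have $\partial_jq_l=\alpha_l(z_j)/2$ for $l\geq1$, and
$\partial_j\om(\zeta)=S(z_j,\zeta)\,\om(\zeta)$.

\vskip .1cm
(ii) In each coordinate chart there are meromorphic functions $A$ and $B$, depending on $q$
but not on $\om$, such that
\be\label{AB}
\partial_j\log\frac{\varrho}{\om'_j}=A(z_j)-\frac{h_j}{3}\ ,\qquad
\partial_jh_j=\frac{\om'''(z_j)}{3\om'_j}-h_j^2+B(z_j)\ .
\ee
The poles of $A$ are simple and lie in $\St$, and its residue at each point of $\Sigma$ is
$4/3$. The poles of $B$ are at most double and lie in $\St\setminus\Sigma$.}
\end{lemma}
{\it Proof.} (i) The first formula is the derivative of Abel's relation. The function
$\partial_j\om/\om$ vanishes at $q_0$. Its poles are simple and lie at $z_j$, with residue
$-1$, and at $q_1,\dots,q_\gamma$. Apply the residue theorem to its product with
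$S(\cdot,\zeta)$.

\vskip .1cm
(ii) Write $\om(z)=(z-z_j)G(z)$. Then $h_j=(G'/G)(z_j)$, and by (i) the second formula holds
with $B(z)=\partial_\zeta\bigl(S(z,\zeta)-(z-\zeta)^{-1}\bigr)|_{\zeta=z}$.

Near any divisor we have, up to units independent of $w_0$,
$$\varrho=w_0^{k\theta-1}\prod_{i<l}(z_i-z_l)^{2/3}\prod_i(z_i-q_0)^{-k\theta}\ ,$$
\be\label{local}
\om_j'=w_0\prod_{i\neq j}(z_j-z_i)\prod_{p\in\St}(z_j-p)^{-2}\prod_i(z_i-q_0)^{-1}\ ,
\ee
where only differences of nearby points are retained. With the same convention, the polar
part of $h_j$ is $\sum_{i\neq j}(z_j-z_i)^{-1}-2\sum_p(z_j-p)^{-1}$. So the expression
$\partial_j\log(\varrho/\om_j')+h_j/3$ is independent of $w_0$, is symmetric in the other
zeros, and has poles only where $z_j\in\St$. These poles are simple, with residue $2-2/3$ at
$\Sigma$. For fixed $q$ and $z_j\notin\St$ the expression is a holomorphic function on the
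projective space $|K_C+2\St-z_j|$. Hence it does not depend on $\om$. \hfill$\square$

\subsection{Second order operator}
Define
$$L=-\sum_{j=1}^d\frac{1}{\om_j'}\Bigl(a(z_j)\,\partial_j^2+b(z_j)\,\partial_j\Bigr)\ ,
\qquad b=2aA+\tfrac43\,a'\ .$$
We denote by $L^*$ its formal adjoint, and put
$$\Gamma(\psi,\chi)=-\sum_j\frac{a(z_j)}{\om_j'}\,\partial_j\psi\,\partial_j\chi\ .$$

\begin{lemma}\label{oper}{\slshape
(i) The operator $L$ does not depend on the local coordinates on $C$. It has holomorphic
coefficients on $\VV^\circ=\VV\cap\{w_0w_1\cdots w_\gamma\neq0\}$.

\vskip .1cm
(ii) At a generic point, $L^*\varrho=0$.

\vskip .1cm
(iii) On functions of $q$ and $(w_p)_{p\in\St}$ the operator $L$ acts as
\be\label{bessel}
L_0=\sum_{p\in\Sigma}\Bigl(w_p\frac{\partial^2}{\partial w_p^2}
+\theta\frac{\partial}{\partial w_p}\Bigr)\ .
\ee}
\end{lemma}
{\it Proof.} (i) Mark by a tilde the quantities computed in another coordinate $\zeta(z)$ at
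$z_j$. Then $\om_j'=\tilde\om_j'\zeta'^2$, $\varrho=\tilde\varrho\,\zeta'$ and
$h_j=\tilde h_j\zeta'+3\zeta''/2\zeta'$. Hence $A=\tilde A\zeta'-\zeta''/2\zeta'$ and
$b=\tilde b\zeta'-a\zeta''/\zeta'$. This is the rule which makes the $j$-th term of $L$
invariant.

On $\VV^\circ$ no zero lies at $q_0,\dots,q_\gamma$. The poles of $a$ and $b$ at $\Sigma$ are
cancelled by $1/\om_j'$, see \rf{local}. So for a holomorphic $\psi$ the function $L\psi$ has at
most simple poles along $z_i=z_j$. Being symmetric in the zeros, it is holomorphic.

\vskip .1cm
(ii) By definition,
$$-L^*\varrho=\sum_j\Bigl(\partial_j^2\bigl(a(z_j)\varrho/\om_j'\bigr)
-\partial_j\bigl(b(z_j)\varrho/\om_j'\bigr)\Bigr)\ .$$
By \rf{AB}, the $j$-th term is $\varrho/\om_j'$ times the value at $z_j$ of
\be\label{cancel}
a\Bigl(\frac{4h_j^2}{9}-\frac{\om'''}{9\om'}\Bigr)+\frac{h_j}{3}\,(b-2aA-2a')+r
=-\frac19\Bigl(\frac{a\om'''}{\om'}+2a'h_j-4ah_j^2\Bigr)+r\ .
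\ee
Here
$$r=a''+2a'A+a\,(A^2+DA-B/3)-Db-bA\ ,\qquad
D=\partial_z+\tfrac12\sum_l\alpha_l(z)\,\partial_{q_l}\ ,$$
does not depend on $\om$. The right hand side of \rf{cancel}, divided by $\om'_j$, is the
residue at $z_j$ of the local differential
$$\Omega=\Bigl(\frac{r}{\om}-\frac{a\,\om''}{9\,\om^2}\Bigr)dz\ .$$
For generic $\om$ this differential is regular at $\St$. At $q_0,\dots,q_\gamma$ this holds
because $r$ has at most a double pole. At $p\in\Sigma$ we have $a=1/z$, $A\sim4/(3z)$ and
$b\sim4/(3z^2)$, whence
$$r\sim\Bigl(2-\frac83+\frac49+\frac83-\frac{16}{9}\Bigr)z^{-3}=\frac23\,z^{-3}\ .$$
So both terms of $\Omega$ have the polar part $2/(3w_pz)$, and the pole cancels.

Now take any $\om\neq0$ and surround its zeros by small coordinate circles. For generic nearby
differentials, $-L^*\varrho/\varrho$ is the sum of the integrals of $\Omega/2\pi i$ over these
circles. Thus $L^*\varrho/\varrho$ extends to a holomorphic function on $V_{\St}\setminus0$. It is
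homogeneous of degree $-1$, and therefore vanishes.

\vskip .1cm
(iii) Let $\psi,\chi$ be any of the functions $q_l$ and $w_p$, $p\in\St$. By Lemma
\ref{var}(i), $\partial_j\psi$ is the value at $z_j$ of a differential $\phi_\psi$. Namely,
$\phi_{w_0}=0$ and
$$\phi_{q_l}=\tfrac12\alpha_l\ ,\qquad\phi_{w_p}=w_pS(z,p)\quad(p\in\Sigma)\ ,\qquad
\phi_{w_l}=w_lS_l(z)+\tfrac12\rho_l\alpha_l\quad(l\geq1)\ .$$
Here $\rho_l$ is the residue of $\om$ at $q_l$, and $S_l$ is the constant term of the Laurent
expansion of $S$ at $\zeta=q_l$. All $\phi_\psi$ have only simple poles, lying in $\St$. Applying
Lemma \ref{var}(i) once more, we see that $\partial_j^2\psi$ is the value at $z_j$ of an
expression with at most double poles in $\St$. This expression is regular at $p\in\Sigma$
unless $\psi=w_p$. In that case its pole at $p$ is at most simple, since the double poles
cancel in $S^2+\partial_zS$.

Consequently, $L\psi$ and $\Gamma(\psi,\chi)$ have the form
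$$-\sum_j\Res_{z_j}(Q/\om)=\sum_{p\in\St}\Res_p(Q/\om)$$
with a meromorphic quadratic differential $Q$. Only poles of $Q$ of order $3$ contribute.
They occur in two cases, both at $p\in\Sigma$: for $Lw_p$, where
$Q\sim b\,\phi_{w_p}\sim\frac43w_pz^{-3}$, and for $\Gamma(w_p,w_p)$, where
$Q=a\,\phi_{w_p}^2\sim w_p^2z^{-3}$. So $Lw_p=\theta$ and $\Gamma(w_p,w_p)=w_p$ for $p\in\Sigma$,
and all the other values are zero. The chain rule gives \rf{bessel}. \hfill$\square$

\subsection{Calculation of the Laplace transform}\label{secLaplace}
Let $dm=dq\,dm_{\St}$ be the measure on the real points of $\VV$, carried by the cones
$V^+_{\St}$. It is locally finite: it is homogeneous of positive degree, and in terms of the
zeros its density involves only the positive powers $|z_i-z_j|^{2/3}$.

\begin{lemma}\label{weak}{\slshape
The distribution $L^*m$ vanishes on the real points of $\VV^\circ$.}
\end{lemma}
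{\it Proof.} Otherwise take a point of its support with the largest number of distinct
zeros. At nearby points of the support no multiple zero splits. Use as local coordinates
$w_0$ and the coefficients of the Weierstrass polynomials. The real zeros at our point have
even multiplicities.

Suppose that all real zeros are double and all other zeros are simple. Then $m$ is an
analytic function times $\prod(\delta_i)_+^{-1/6}$, where the $\delta_i$ are the discriminants,
up to sign, of the quadratic factors; they can be included in a coordinate system. So $L^*m$
is an analytic function times the distribution $\prod(\delta_i)_+^{-13/6}$. By Lemma
\ref{oper}(ii) this function is zero, a contradiction.

In the remaining case there is a real zero of multiplicity $s\geq4$ or a nonreal zero of
multiplicity $s\geq2$. Let $c_2,\dots,c_s$ be the coefficients of its Weierstrass polynomial,
centered at the mean of the roots. Put $\chi_\ve=\chi(c_2/\ve^2,\dots,c_s/\ve^s)$, where $\chi$
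is a cutoff function equal to $1$ near $0$. For a test function $\psi$ with small support,
$$\langle L^*m,\psi\rangle=\int L(\chi_\ve\psi)\,dm\ .$$
By \rf{local}, the holomorphic function $\Gamma(c_i,c_j)$ vanishes to order at least
$i+j-s-1$ in the differences of the $s$ roots. For a nonreal zero $\Gamma(c_i,\bar c_j)=0$.
Hence $L(\chi_\ve\psi)=O(\ve^{-s-1})$. On the other hand, by weighted homogeneity the support
of $\chi_\ve\psi$ has mass $O(\ve^{\,\iota})$ for a real zero and $O(\ve^{2\iota})$ for a nonreal
one, where
$$\iota=(2+\dots+s)-\frac{s(s-1)}{6}=\frac{(s-1)(s+3)}{3}\ .$$
We have $\iota>s+1$ for $s\geq4$ and $2\iota>s+1$ for $s\geq2$. Letting $\ve\to0$ we get
$\langle L^*m,\psi\rangle=0$, again a contradiction. \hfill$\square$

\vskip .2cm
\noindent{\it Proof} of Proposition \ref{main}. Since $w$ is proper on the cones, Lemmas
\ref{oper}(iii) and \ref{weak} give $\int L_0\psi\,dm=0$ for every compactly supported smooth
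$\psi(q,w)$ which vanishes near $w_0\cdots w_\gamma=0$. The operator $L_0$ does not involve
$q$ or $w_0,\dots,w_\gamma$. So by dominated convergence we may take
$\psi=\chi(q)\exp(-\sum u_pw_p)$ with any test function $\chi$. It follows that, for almost
every $q$,
$$\sum_{p\in\Sigma}\Bigl(u_p^2\frac{\partial}{\partial u_p}+\theta u_p\Bigr)\Phi_{\St}=0\ .$$
Fix such a $q$ and put $v_p=1/u_p$. The equation says that $\Phi_{\St}\prod_{p\in\St}u_p^\theta$
does not change when the same positive number is added to all $v_p$, $p\in\Sigma$. Removing
$q_0,\dots,q_\gamma$ one at a time by Lemma \ref{remove}, we obtain the same property for
$$\Psi(v)=\Phi_\Sigma(u)\prod_{p\in\Sigma}u_p^\theta\ .$$
The function $\Psi$ is continuous and homogeneous of degree $0$. With
$\mathbf1=(1,\dots,1)$ we get
$\Psi(v)=\Psi(v+s\mathbf1)=\Psi(\mathbf1+v/s)\to\Psi(\mathbf1)$ as $s\to\infty$. Thus
$\Phi_\Sigma=\const\prod u_p^{-\theta}$, and the Laplace transform determines the measure.
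\hfill$\square$

\section{Product formulas}
\subsection{Integration over the curve of lower degree}
Let $n\geq2$, and let $f\in\HH_n$ define a smooth complex curve $C$; this is true for almost
all $f$. The genus of $C$ is $(n-1)(n-2)/2$. Its real locus bounds the preimage of a
half-plane under $y/x$, and is oriented by $x\,dy-y\,dx$. Let $K_f$ be the cone of real forms
$g$ of degree $n-1$ such that $g/f_t>0$ on $C(\R)$. Then $(f,g)\in\II_n$ if and only if
$g\in K_f$ and $g(e)=1$. For a point $o$ of the hyperbolicity cone, the measure
$|T(f,g)|^{-1/6}dg$ on $K_f$ induces a measure on the slice $g(o)=1$.

\begin{proposition}\label{down}{\slshape
The measure on the slice $g(o)=1$ is finite. Normalize it to mass one. Let $v\in\R^3$ be
not proportional to $o$, and let $\upsilon$ be the roots of $s\mapsto f(v+so)$. Then the roots of
$s\mapsto g(v+so)$ have the law $\Lambda(\upsilon,\cdot)$.}
\end{proposition}
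{\it Proof.} Under the projection of $C$ from $o$, real points have only real preimages.
So this projection is unramified on $C(\R)$, that is, $\partial_of\neq0$ there. Moving $o$ to
$e$ we see that $\partial_of/f_t>0$ on $C(\R)$. Hence the projection is monotone for our
orientation, and its fiber $\Sigma$ on the line $\ell=0$ through $o$ and $v$ is separating.

By adjunction, the map
$$g\mapsto\frac{g\,(x\,dy-y\,dx)}{f_t\,\ell^2}$$
identifies the forms of degree $n-1$ with $V_\Sigma$, and the closure of $K_f$ with
$V_\Sigma^+$. The polynomials $T(f,\cdot)$ and $\Dis_\Sigma$ have the same irreducible zero set
and the same degree $n(3n-5)$, so they are proportional. In the expansion
$$\frac{g(v+so)}{f(v+so)}=\sum_i\frac{w_i}{s-\upsilon_i}$$
the coefficients $w_i$ are constant positive multiples of the $w_p$, and
$\sum w_i=g(o)/f(o)$. It remains to apply Proposition \ref{main}. \hfill$\square$

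\vskip .2cm
For $o=e$ and $w_p=(g/f_t)(p)$, the constant of Proposition \ref{main} equals
\be\label{cM}
M(f)\,\Gamma(n\theta)/\Gamma(\theta)^n\ ,
\ee
where $\Gamma$ now stands for the gamma function. In particular, $0<M(f)<\infty$.

\subsection{Integration over the curve of higher degree}
For interlacing spectra $\la$, $\la'$ of sizes $n+1$, $n$ put
$$Q(\la',\la)=\Delta(\la)\,\Delta(\la')^{1-2\theta}\prod_{i,j}|\la_i-\la_j'|^{\theta-1}\ ,$$
and put $Q=0$ for other pairs.

\begin{proposition}\label{up}{\slshape
Let $g\in\HH_n$ define a smooth curve, and let $\la'=\la(g)$, $\mu'=\mu(g)$. Consider the
measure $|T(f,g)|^{-1/6}df$ on the set of $f$ with $(f,g)\in\II_{n+1}$. Its image under
$f\mapsto(\la(f),\mu(f))$ is
$$c_n\,M(g)\,Q(\la',\la)\,Q(\mu',\mu)\,d\la\,d\mu\ ,$$
where $c_n>0$ depends only on $n$.}
\end{proposition}
{\it Proof.} {\bf 1.} Write $f=(t-t_1x-t_2y)\,g-h$, where the form $h$ has degree less than
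$n$ in $t$. The pair $(f,g)$ lies in $\II_{n+1}$ if and only if $h/g_t>0$ at the nonzero real
zeros of $g$. Let $\Sigma'$ and $\Sigma''$ be the sections of the curve $g=0$ by the lines $y=0$
and $x=0$. Their union $\Sigma$ is separating, with $a=x/y-y/x$. The map
$$h\mapsto\frac{h\,(x\,dy-y\,dx)}{g_t\,x^2y^2}$$
is an isomorphism onto $V_\Sigma$. As a polynomial in $h$, the invariant $T(f,g)$ has degree
$n(3n-1)$, and as before we may take it for $\Dis_\Sigma$. The $w_p$ are the values of $h/g_t$
at the points $(\la_i',1,0)$ and $(\mu_i',0,1)$. By Proposition \ref{main}, the image of our
measure in the variables $t_1,t_2,w$ is
$$c(g)\,dt_1\,dt_2\prod_{p\in\Sigma}w_p^{\theta-1}dw_p\ .$$
The variables $t_1$ and $(w_p)_{p\in\Sigma'}$ parametrize the polynomial $f(t,1,0)$. Comparing
both sides with the Lebesgue measure in its coefficients, we find
$\Delta(\la')\,dt_1\prod_{\Sigma'}dw_p=\Delta(\la)\,d\la$. Also
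$\prod_{\Sigma'}w_p=\Delta(\la')^{-2}\prod|\la_i-\la_j'|$. The same holds for $\mu$. This gives
the required formula with $c(g)$ in place of $c_nM(g)$.

\vskip .1cm
{\bf 2.} For $n=1$ the number $c(g)$ is constant, see the Example in Section
\ref{secforms}. Let $n\geq2$. We remove the points of $\Sigma''$ one at a time by Lemma
\ref{remove}, using the coordinate $-x/y$. The subspace $V_{\Sigma'}$ consists of
$h=x^2h_0$, where $h_0$ is any form of degree $n-1$. The polar coefficients $\rho_p,w_p$,
$p\in\Sigma''$, determine $h$ modulo $x^2$ by interpolation, and
$$dh=\Delta(\mu')^2\,dh_0\prod_{p\in\Sigma''}d\rho_p\,dw_p\ .$$
Let $D(g,h_0)$ be the coefficient of $\prod_{\Sigma''}\rho_p^2$ in $T(f,g)$, divided by
$\prod_{\Sigma''}(h_0/g_t)(p)^2$. This is the normalization of $\Dis_{\Sigma'}$ produced by Lemma
\ref{remove}(i). So $D(g,h_0)=U(g)\,T(g,h_0)$ for a rational function $U$, and by Lemma
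\ref{remove}(ii) and \rf{cM},
\be\label{cU}
c(g)=\const\cdot\Delta(\mu')^2\,|U(g)|^{-1/6}M(g)\ .
\ee

{\bf 3.} Let $g$ be any complex form with $g(e)=1$ such that $g(t,0,1)$ has simple roots. Its
curve is reduced, so a generic $h_0$ meets it transversally and away from $x=0$. For
$h=x^2h_0$ the intersection $f=g=0$ consists of simple points and of $n$ double points on
$x=0$. Near this pair the hypersurface $T=0$ is the union of $n$ smooth hypersurfaces, given
by the discriminants of the double points. They are distinct, since their differentials along
$V_\Sigma$ are nonzero multiples of the $dw_p$. The polynomial $T$ is reduced, so it is a unit
times the product of these discriminants. Hence $D(g,h_0)$ is finite and nonzero, and so is
$U(g)$.

Thus $U$ is a constant times a power of the discriminant of $g(t,0,1)$. By \rf{cU},
$c(g)/M(g)=\const\cdot\Delta(\mu')^r$ for some $r$. The left hand side does not change when
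$x$ and $y$ are exchanged. Therefore $r=0$. \hfill$\square$

\begin{corollary}\label{indep}{\slshape
(i) The image of $M(f)\,df$ under $f\mapsto(\la(f),\mu(f))$, $f\in\HH_n$, is a finite positive
multiple of $\Delta(\la)^{2\theta}\Delta(\mu)^{2\theta}d\la\,d\mu$. In particular, for almost all
$(\la,\mu)$ there is a conditional probability measure $\Pi_{\la,\mu}$ on $\HH_n$.

\vskip .1cm
(ii) Condition $\sigma_n$ on $\la(f)=\la$ and $\mu(f)=\mu$. Then $\la'=\la(g)$ and $\mu'=\mu(g)$
are independent, with the laws $\Lambda(\la,\cdot)$ and $\Lambda(\mu,\cdot)$. Given also
$\la'$ and $\mu'$, the form $g$ has the law $\Pi_{\la',\mu'}$.}
\end{corollary}
{\it Proof.} The statement (i) is clear for $n=1$. Assume it for $n-1$. By Proposition
\ref{up}, the image of $\sigma_n$ in the variables $(\la,\mu,g)$ is
$$\const\cdot\Delta(\la')^{2\theta}Q(\la',\la)\,\Delta(\mu')^{2\theta}Q(\mu',\mu)\;
d\la\,d\mu\,d\la'\,d\mu'\;\Pi_{\la',\mu'}(dg)\ .$$
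By \rf{DA},
$\Delta(\la')^{2\theta}Q(\la',\la)\,d\la'=\const\cdot\Delta(\la)^{2\theta}\Lambda(\la,d\la')$.
Both statements for $n$ follow. \hfill$\square$

\subsection{Sums and products of spectra}
Suppose that all entries of $\la=\la(f)$ and $\mu=\mu(f)$ are positive, $f\in\HH_n$. Then
$o=(0,0,-1)$ and $(0,-1,0)$ lie in the hyperbolicity cone. So the roots $\nu^\times(f)$ of
$s\mapsto f(0,1,-s)$ are real and positive, and
\be\label{det}
\prod_i\nu^\times_i(f)=\prod_i\frac{\la_i}{\mu_i}\ ,\qquad
\nu_1^\times(f)\leq\frac{\la_1}{\mu_n}\ .
\ee
The inequality holds because for $\la_1<t<s\mu_n$ both $(t,1,0)$ and $(-t,0,-s)$ lie in the
cone. We write $\mu^{-1}$ for the spectrum with the entries $1/\mu_i$, and $\E_{\la,\mu}$ for the
expectation with respect to $\Pi_{\la,\mu}$.

\begin{proposition}\label{model}{\slshape
(i) For almost all spectra $\la,\mu$ of size $n$ and all $\xi\in\C^n$,
$$\E_{\la,\mu}\,J_n(\nu(f);\xi)=J_n(\la;\xi)\,J_n(\mu;\xi)\ .$$

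(ii) For almost all positive spectra $\la,\mu$ and all partitions $\kappa$ with at most $n$
parts,
$$\E_{\la,\mu}\,P_\kappa(\nu^\times(f))=P_\kappa(\la)\,P_\kappa(\mu^{-1})\ .$$}
\end{proposition}
{\it Proof.} For $n=1$ we have $f=t-\la x-\mu y$, and both statements are clear. We proceed by
induction and use the conditional law of $(f,g)$ from Corollary \ref{indep}(ii).

\vskip .1cm
(i) By Proposition \ref{down}, given $f$, the spectrum $\nu(g)$ has the law
$\Lambda(\nu(f),\cdot)$. So by \rf{recJ} and \rf{trace} the left hand side is the expectation of
$$e^{\xi_n(|\la|-|\la'|)}\,e^{\xi_n(|\mu|-|\mu'|)}\,J_{n-1}(\nu(g);\xi_1,\dots,\xi_{n-1})\ .$$
Condition on $\la'$ and $\mu'$. By the induction hypothesis the last factor turns into the
product of the functions $J_{n-1}$ at $\la'$ and $\mu'$. Since $\la'$ and $\mu'$ are independent,
\rf{recJ} gives the result.

\vskip .1cm
(ii) By \rf{recP} and \rf{det} we may assume $\kappa_n=0$. Multiply the law of $(f,g)$ by the
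weight $g(o)^{-n\theta}=(\mu_1'\cdots\mu_{n-1}')^{-n\theta}$ and normalize it. By Proposition
\ref{down} the mean of this weight given $f$ depends only on $\mu$, so the law of $f$ does not
change. The spectra $\la'$ and $\mu'$ remain independent. The law of $\la'$, and the law of $g$
given $\la'$ and $\mu'$, also remain the same.

The measure on $K_f$ is homogeneous of degree $n\theta$. Hence, given $f$, the form $g/g(o)$
is now distributed according to the normalized measure on the slice $g(o)=1$. Apply
Proposition \ref{down} to the lines $t=0$ and $x=0$, both of which pass through $o$. We see
that $\nu^\times(g)$ has the law $\Lambda(\nu^\times(f),\cdot)$, and that $\mu'^{-1}$ has the law
$\Lambda(\mu^{-1},\cdot)$. With expectations taken for the new law, \rf{recP} and the induction
hypothesis give
$$\E\,P_\kappa(\nu^\times(f))=\E\,P_\kappa(\nu^\times(g))
=\E\,P_\kappa(\la')P_\kappa(\mu'^{-1})=P_\kappa(\la)\,P_\kappa(\mu^{-1})\ .\qquad\square$$

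It remains to remove the exceptional set of spectra.

\begin{theorem}{\slshape
Let $\beta=8/3$, and let $\la$ and $\mu$ be spectra of any size $N$.

\vskip .1cm
(i) There is a compactly supported probability measure $\pi_{\la,\mu}$ on spectra such that
\rf{prod} holds for all $\xi\in\C^N$.

\vskip .1cm
(ii) If $\la$ and $\mu$ are positive, there is a compactly supported probability measure
$\pi^\times_{\la,\mu}$ on positive spectra such that
$$P_\kappa(\la)\,P_\kappa(\mu)=\int P_\kappa(\nu)\,d\pi^\times_{\la,\mu}(\nu)$$
for all partitions $\kappa$ with at most $N$ parts.}
\end{theorem}
{\it Proof.} For almost all $\la,\mu$ take the law of $\nu(f)$ under $\Pi_{\la,\mu}$ and the law
of $\nu^\times(f)$ under $\Pi_{\la,\mu^{-1}}$. By \rf{trace} and \rf{det}, their supports stay in
a compact set when $(\la,\mu)$ does. For the remaining $\la,\mu$ pass to a weak limit.
\hfill$\square$

\vskip .2cm
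\noindent{\it Remark.} The value of $\beta$ cannot be changed by changing the exponent of
$T$. With an exponent $s$, the degree of homogeneity of $m_\Sigma$ is
$(1+6s)(\gamma-1)+(2+4s)k$. It is independent of the genus only for $s=-1/6$.

\appendix
\section{Uniform integrability}
\begin{lemma}\label{stab}{\slshape
Let $F(\ve,y)$ be a real polynomial on $\R\times\R^n$, let $y_0\in\R^n$, and let $0<c<1$ be
rational. Suppose that $|F(0,y)|^{-2c}$ is integrable near $y_0$ in $\C^n$. Then $y_0$ has a
neighborhood $U\subset\R^n$ such that $\int_U|F(\ve,y)|^{-c}dy$ is bounded for all sufficiently
small real $\ve$.}
\end{lemma}
{\it Proof.} The assumption means that the pair $(\C^n,\,c\operatorname{div}F(0,\cdot))$ is
Kawamata log terminal near $y_0$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair
$(\C^{n+1},\,\{\ve=0\}+c\operatorname{div}F)$ is purely log terminal near $(0,y_0)$. Take a log
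resolution defined over $\R$. Cover the real points over $(0,y_0)$ by finitely many charts in
which, up to units,
$$\ve=\prod_iu_i^{a_i}\ ,\qquad
|F|^{-c}\,\Bigl|\frac{d\ve}{\ve}\,dy\Bigr|=\prod_i|u_i|^{b_i}\Bigl|\frac{du_i}{u_i}\Bigr|\ .$$
Pure log terminality means that $b_i>0$, except for the strict transform of $\ve=0$, where
$b_i=0$. Choose an index $j$ with $a_j>0$, taking the index of the strict transform if it
occurs in the chart, and absorb the unit in $\ve$ into $u_j$. The level set of $\ve\neq0$
projects at most two-to-one to the coordinates $u_i$, $i\neq j$. On this level set
$|F|^{-c}|dy|$ is at most a constant times $\prod_{i\neq j}|u_i|^{b_i-1}|du_i|$, which is
integrable and does not depend on $\ve$. The case $\ve=0$ follows by Fatou's lemma.
\hfill$\square$

\end{document}
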